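\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Exact}{\operatorname{Exact}}
\newcommand{\hdim}{\dim_{\mathrm H}}
\newcommand{\bta}{{\boldsymbol\theta}}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[Exact approximation in the full range]{Hausdorff dimension for exactly approximable matrices: the full range of approximation functions}
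\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J83, 11J20, 11J06, 28A78}
\keywords{Exact approximation, inhomogeneous approximation, Hausdorff dimension, Hall's ray}

\begin{abstract}
Let $\psi:\N\to(0,\infty)$ be non-increasing and let $\bta\in\R^m\setminus\Z^m$. We compare the set $W_{m,n}(\psi,\bta)$ of $\psi$-approximable matrices with its subset $\Exact_{m,n}(\psi,\bta)$ of exactly approximable ones. With no further assumption on $\psi$, we prove that
\[
\hdim W_{m,n}(\psi,\bta)-\hdim\Exact_{m,n}(\psi,\bta)\asymp
\limsup_{Q\to\infty}\frac1{\log Q}\sum_{q\le Q}\frac{\min\{1,q^n\psi(q)^m\}}q .
\]
This gives a necessary and sufficient condition for the two dimensions to agree, which He, Li and Wang had proved when $\psi$ has lower order greater than $n/m$. For $\bta\in\Z^m$ the same estimate holds when $q^{n/m}\psi(q)$ is eventually below a positive constant. As a consequence, the Lagrange spectrum of every fixed shift contains a Hall ray, in all dimensions.
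\end{abstract}
\maketitle

\section{Introduction}

Write $|\cdot|$ for the maximum norm of a vector or a matrix, and $\|\cdot\|$ for the distance to the nearest integer vector. For a non-increasing function $\psi:\N\to(0,\infty)$ and $\bta\in\R^m$, let $W_{m,n}(\psi,\bta)$ be the set of real $m\times n$ matrices $A$ for which $\|A\bq-\bta\|<\psi(|\bq|)$ has infinitely many solutions $\bq\in\Z^n\setminus\{0\}$. By Dodson \cite{Dod} and Levesley \cite{Lev},
\[
\hdim W_{m,n}(\psi,\bta)=\min\Big\{mn,\ m(n-1)+\frac{m+n}{1+\tau_\psi}\Big\},\qquad
\tau_\psi:=\liminf_{q\to\infty}\frac{-\log\psi(q)}{\log q}.
\]

\begin{definition}
The set of \emph{exactly approximable} matrices is
\[
\Exact_{m,n}(\psi,\bta):=W_{m,n}(\psi,\bta)\setminus\bigcup_{0<c<1}W_{m,n}(c\psi,\bta).
\]
\end{definition}

For $\bta=0$ these sets were first studied by Jarn\'ik \cite{Jar}. Under the assumption $\psi(q)=o(q^{-n/m})$, their dimension was found by Bugeaud \cite{Bug} and Bugeaud and Moreira \cite{BM} for $m=n=1$, and by Bandi and de Saxc\'e \cite{BS} for $n=1$. The latter authors note that their method also applies to matrices; see also Schleischitz \cite{Sch}. Arbitrary shifts were treated recently.

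\begin{theoremA}[He, Li and Wang \cite{HLW}]
If $\psi$ is non-increasing and $\tau_\psi>n/m$, then $\hdim\Exact_{m,n}(\psi,\bta)=\hdim W_{m,n}(\psi,\bta)$ for every $\bta\in\R^m$.
\end{theoremA}

We are concerned with the remaining range $\tau_\psi\le n/m$. Three difficulties appear there.
\begin{enumerate}
\item \emph{Divergence.} The series $\sum q^{n-1}\psi(q)^m$ may diverge. Then the sets to be avoided cover almost every matrix, whereas the proof of Theorem A needs their total measure to be small.
\item \emph{Hall's ray.} For $\psi(q)=\epsilon q^{-n/m}$, an exactly approximable matrix has approximation constant equal to $\epsilon$. So even non-emptiness, for all small $\epsilon$, implies an analogue of Hall's theorem on the Lagrange spectrum \cite{Hall}.
\item \emph{Large values.} The function $q^{n/m}\psi(q)$ may be unbounded. Then no matrix that is badly approximable in the homogeneous sense is exactly approximable.
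\end{enumerate}

\begin{remark}
Our main tool is the following observation. If $\mathbf k\in\Z^m\setminus\{0\}$ and $A^T\mathbf k\in\Z^n$, then
\[
\|A\bq-\bta\|\ge \|\mathbf k\cdot\bta\|/(m|\mathbf k|)\qquad\text{for all }\bq.
\]
Staying close to such a rational subspace lets us pass the scales where $\psi$ is large. Moreover, on such a subspace only finitely many $\bq$ matter, so an exact approximation can be produced by an intermediate value argument. This argument is continuous for $m\ge2$ and discrete for $m=1$. A separate dynamical argument is needed for $\bta\in\Z^m$, and for rational shifts when $m=n=1$.

The inequality above is the easy half of the classical transference principle \cite[Chapter V]{Cas}. Very good homogeneous approximations were used to build badly approximable targets in \cite{BKLR,KKL}.
\end{remark}

The answer is governed by the quantity
\[
\sigma_\psi:=\limsup_{Q\to\infty}\frac1{\log Q}\sum_{q\le Q}\frac{\min\{1,q^n\psi(q)^m\}}q\in[0,1].
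\]
We use the convention $\hdim\varnothing=0$.

\begin{theorem}\label{t:main}
Let $m,n\ge1$ and $\bta\in\R^m\setminus\Z^m$. For every non-increasing $\psi:\N\to(0,\infty)$,
\begin{equation}\label{e:main}
C^{-1}\sigma_\psi\le\hdim W_{m,n}(\psi,\bta)-\hdim\Exact_{m,n}(\psi,\bta)\le C\sigma_\psi .
\end{equation}
In particular, the two dimensions are equal if and only if $\sigma_\psi=0$. For $\bta\in\Z^m$ the same holds whenever $\limsup_{q\to\infty} q^{n/m}\psi(q)<\kappa$.

The positive constants $C$ and $\kappa$ depend only on $m$ and $n$, except that $C$ may depend on the denominator of $\bta$ when $m=n=1$ and $\bta\in\Q$.
\end{theorem}

Some restriction is necessary for $\bta\in\Z^m$. Indeed, by Dirichlet's theorem the exact set is then empty if $\limsup q^{n/m}\psi(q)>1$. The condition $\sigma_\psi=0$ holds for every $\psi(q)=o(q^{-n/m})$, and also for many $\psi$ with $q^{n/m}\psi(q)$ unbounded.

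\begin{corollary}\label{c:hall}
Let $m,n\ge1$, $\bta\in\R^m$ and $L_\bta(A):=\liminf_{|\bq|\to\infty}|\bq|^{n/m}\|A\bq-\bta\|$. Every sufficiently small $\epsilon>0$ is a value of $L_\bta$, and
\[
mn-C\epsilon^m\le\hdim\{A:L_\bta(A)=\epsilon\}\le\hdim\{A:L_\bta(A)\ge\epsilon\}\le mn-C^{-1}\epsilon^m .
\]
\end{corollary}

For $\bta=0$, Kleinbock \cite{Kl26} proved a density theorem for the multidimensional Lagrange spectrum. A Hall ray was then obtained by Cheung, Wang and Zhang \cite{CWZ} for vectors in $\R^2$, and in \cite{HR} for simultaneous approximation in every dimension. For the set $\{L_\bta\ge\epsilon\}$, Simmons \cite{Sim} found the asymptotics of the dimension when $\bta=0$. Kim, Kim and Lim \cite{KKL} bounded its codimension from below by a power of $\epsilon$ for all $\bta$, and Corollary \ref{c:hall} gives the correct power.

We quote Theorem A for $\tau_\psi>n/m$, where $\sigma_\psi=0$. We determine neither the best $\kappa$ nor the precise dimension when $\sigma_\psi>0$.

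\subsection{Notation}
Put $d=m+n$, $\nu=n/m$ and $\omega=1+\nu$. Points of $\R^d=\R^m\times\R^n$ are written $v=(\bx,\by)$, and $|\by|$ is the \emph{height} of $v$. The standard bases of $\R^m$ and $\R^n$ are $(e_i)$ and $(f_j)$, and $|\cdot|_1$ is the $\ell^1$-norm. Let
\[
g_t(\bx,\by)=(e^{\nu t}\bx,e^{-t}\by),\qquad u_B(\bx,\by)=(\bx+B\by,\by),
\]
so that $g_tu_Bg_{-t}=u_{e^{\omega t}B}$. For real $x>0$ put
\[
\psi(x)=\psi(\lceil x\rceil),\qquad \ell(x)=x^\nu\psi(x),\qquad \psi_t(x)=e^{\nu t}\psi(e^tx).
\]
Then $\sigma_\psi=\limsup_{t\to\infty}t^{-1}\int_0^t\min\{1,\ell(e^s)\}^m\,ds$. Constants implied by $\ll$, $\asymp$ and $O(\cdot)$ depend only on $m$, $n$ and any subscripts, unless stated otherwise.

\subsection{Organization of the paper}
Section \ref{s:pre} collects facts on lattices. Section \ref{s:set} states two propositions, which are proved in Sections \ref{s:step}--\ref{s:rat}. The lower and upper bounds for $\hdim\Exact_{m,n}(\psi,\bta)$ are completed in Sections \ref{s:low} and \ref{s:up}.

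\section{Preliminaries}\label{s:pre}

\subsection{Grids and dual vectors}
A \emph{grid} $\Gamma$ is a translate of a unimodular lattice $\Lambda\subset\R^d$. Let $\lambda(\Gamma)$ be the least norm of a non-zero point of $\Gamma$. By Minkowski's theorems, a subgroup of $\Lambda$ of rank $k$ has covolume $\gg\lambda(\Lambda)^k$. If $\lambda(\Lambda)\ge\delta$, then $\Lambda$ and its dual $\Lambda^*$ have dual bases of norm $O_\delta(1)$.

The \emph{phase} of $\zeta=(\zeta_x,\zeta_y)\in\Lambda^*$ is $\varphi(\zeta,\Gamma)=\|\langle\zeta,v\rangle\|$, which is the same for all $v\in\Gamma$. For $v=(\bx,\by)\in\Gamma$ and any matrix $B$,
\begin{equation}\label{e:dual}
\varphi(\zeta,\Gamma)\le|\langle\zeta,v\rangle|=\big|\zeta_x\cdot(\bx+B\by)+(\zeta_y-B^T\zeta_x)\cdot\by\big|.
\end{equation}
On passing from $\Gamma$ to $u_B\Gamma$, the vector $\zeta$ becomes $(\zeta_x,\zeta_y-B^T\zeta_x)$ and keeps its phase.

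\begin{lemma}\label{l:reg}
There is $\delta_0=\delta_0(m,n)\in(0,1)$ with the following property. Let $\lambda(\Lambda)\ge\delta$, let $T$ be large in terms of $\delta$, and let $\Gamma$ be any translate of $\Lambda$. If $B$ is uniformly distributed in $\{|B|\le1/2\}$, then with probability at least $9/10$,
\[
\lambda(g_Tu_B\Gamma)\ge\min\{\delta_0,e^{\nu T/2}\lambda(\Gamma)\}.
\]
\end{lemma}

\begin{proof}
For $v=(\bx,\by)\ne0$ and $r>0$ we have
\begin{equation}\label{e:prob}
\mathbb P(|\bx+B\by|<r)\ll(r/|v|)^m.
\end{equation}
If $|\by|\ge|v|/2n$, this follows by varying one column of $B$. Otherwise $|\bx+B\by|\ge|v|/2$ for all $B$.

There is $H_0=H_0(\delta)$ such that $\Gamma$ has at most $(4H)^d$ points of norm at most $H$ whenever $H\ge H_0$. By \eqref{e:prob}, the points of norm at most $H_0$ cause a failure with probability $O_\delta(e^{-nT/2})$. Any other point causing a failure has norm $O(\delta_0e^T)$. Summing over dyadic $H\ll\delta_0e^T$, these points contribute $\ll\sum_HH^d(\delta_0e^{-\nu T}/H)^m\ll\delta_0^d$.
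\end{proof}

A grid $\Gamma$ with lattice $\Lambda$ is called \emph{regular} if $\lambda(\Gamma)\ge\delta_0$ and $\lambda(\Lambda)\ge\delta_0$.

\begin{lemma}\label{l:xi}
Let $\lambda(\Lambda)\ge\delta_0$, and let $\Gamma_1,\Gamma_2$ be translates of $\Lambda$ not containing $0$. There are a primitive $\xi\in\Lambda^*$ and a matrix $B_0$ such that
\[
|\xi|\asymp1,\qquad|B_0|\le1/10,\qquad B_0^T\xi_x=\xi_y,\qquad\varphi(\xi,\Gamma_i)\gg\lambda(\Gamma_i)\quad(i=1,2).
\]
\end{lemma}

\begin{proof}
Take a bounded basis $\zeta_1,\dots,\zeta_d$ of $\Lambda^*$. Then $\max_j\varphi(\zeta_j,\Gamma_i)\gg\lambda(\Gamma_i)$. Choose a bounded $\xi_0\in\Lambda^*$ such that $\xi_0$ and all $\xi_0+\zeta_j$ lie in the convex cone $\{10|\xi_y|<\xi_x\cdot e_1\}$. By the triangle inequality, for each $i$ one of these vectors, say $\xi_i$, has $\varphi(\xi_i,\Gamma_i)\gg\lambda(\Gamma_i)$. For the same reason one of $\xi_1,\xi_2,\xi_1+\xi_2$ satisfies both bounds. Dividing it by a bounded integer makes it primitive and preserves the bounds. Finally put $B_0=e_1\xi_y^T/(\xi_x\cdot e_1)$.
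\end{proof}

\subsection{Quantitative non-divergence}
We use the theorem of Kleinbock and Margulis \cite{KM98} in the form of \cite[Theorem 2.2]{Kl08}, specialized to polynomial maps.

\begin{proposition}\label{p:KM}
There is $\alpha_0=\alpha_0(m,n)>0$ with the following property. Let $B$ be uniformly distributed in a box $\{|B_{ij}|\le r_{ij}\}$, and let $0<\varrho\le1$. Suppose that $\sup_B\operatorname{covol}(g_Tu_BL)\ge\varrho^{\operatorname{rank}L}$ for every primitive subgroup $L$ of $\Lambda$. Then $\mathbb P\big(\lambda(g_Tu_B\Lambda)<\ve\varrho\big)\ll\ve^{\alpha_0}$ for all $\ve>0$.
\end{proposition}

To check the hypothesis, let $w\in\bigwedge^k\R^d$ have its largest coordinate at $e_I\wedge f_J$. Choose $J'\subset J$ with $\#J'=\min\{\#J,m-\#I\}$, and an injection $\pi:J'\to\{1,\dots,m\}\setminus I$. The coordinate of $u_Bw$ at $e_{I\cup\pi(J')}\wedge f_{J\setminus J'}$ is a polynomial in $B$, in which the monomial $\prod_{j\in J'}B_{\pi(j)j}$ has a coefficient of modulus $|w|$. Hence
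\begin{equation}\label{e:mono}
\sup_B|g_Tu_Bw|\gg|w|\,e^{\min\{k\nu,\,d-k\}T}\prod_{j\in J'}r_{\pi(j)j}.
\end{equation}
The minimum equals $k\nu$ for $k\le m$ and $d-k$ for $k\ge m$.

The next lemma lets us leave a rational subspace at any sufficiently late time.

\begin{lemma}\label{l:exit}
For every $\delta>0$ there is $C_\delta\ge1$ with the following property. Let $\lambda(\Lambda)\ge\delta$, let $\zeta=(\zeta_x,0)$ be primitive in $\Lambda^*$, and let $\Gamma_1,\Gamma_2$ be translates of $\Lambda$. Let $0<r\le1/10$ and $S\ge C_\delta\log(2+|\zeta|/r)$. Then there is $B$ such that
\[
\lambda(g_Su_B\Lambda)\ge\delta_0,\qquad\lambda(g_Su_B\Gamma_i)\ge\min\{\delta_0,\varphi(\zeta,\Gamma_i)/\delta\}\quad(i=1,2),
\]
and every $B'$ with $|B'-B|\le e^{-\omega S}$ satisfies $|B'|\le r$ and $|B'^T\zeta_x|\le C_\delta e^{-S}$.
\end{lemma}

\begin{proof}
Put $T=S-T'$, where $T'$ is a large constant depending on $\delta$. Use orthonormal coordinates on $\R^m$ in which $\zeta_x=Xe_1$. Let $B$ range over the box in which the entries of the first row are at most $e^{-T}/X$ and the other entries are at most $r/4m$. We claim that $\sup_B\operatorname{covol}(g_Tu_BL)\gg1$ for every primitive $L$, if $C_\delta$ is large. Let $k<d$ be the rank of $L$.

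If $k<m$, the injection $\pi$ can avoid the first row, and \eqref{e:mono} gives a bound $\gg_\delta r^me^{\nu T}$. If $m\le k\le d-2$, it gives $\gg_\delta r^me^{T}/X$. Both bounds are large.

If $k=d-1$, the covolume is comparable to the norm of $(e^{-\nu T}\zeta'_x,e^T(\zeta'_y-B^T\zeta'_x))$, where $\zeta'\in\Lambda^*$ is primitive and orthogonal to $L$. For $\zeta'=\pm\zeta$ the supremum is $\gg1$. Otherwise $|\zeta\wedge\zeta'|\gg_\delta1$, so a coordinate of $\zeta'$ other than the first is $\gg_\delta1/X$. The supremum is then $\gg_\delta re^T/X$. This proves the claim.

Proposition \ref{p:KM} now gives $B$ in the box with $\lambda(g_Tu_B\Lambda)\gg1$. The image of $\zeta$ in the dual of this lattice has norm $O(1)$, so $\lambda(g_Tu_B\Gamma_i)\gg\varphi(\zeta,\Gamma_i)$. Apply Lemma \ref{l:reg}, with time $T'$, to the lattice and the two grids. This changes $B$ by at most $e^{-\omega T}$ and gives the required lower bounds. The bounds on $B'$ follow because $e^{-\nu T}X\le1$.
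\end{proof}

\section{Preliminaries for the lower bound}\label{s:set}

We use a large constant $T_0$, a small constant $\gamma$ and a much smaller constant $\kappa$, chosen in this order. They depend only on $m,n$, with one exception: if $m=n=1$ and $\bta$ is rational with denominator $N$, then $\gamma$ and $\kappa$ may depend on $N$, and we take $1/\kappa\in N^3\N$. In Sections \ref{s:set}--\ref{s:rat}, implied constants do not depend on $\gamma$ or $\kappa$.

The right-hand inequality in \eqref{e:main} follows from Theorem A if $\tau_\psi>\nu$. It is trivial, for large $C$, if $\sigma_\psi$ is bounded away from $0$. So until the end of Section \ref{s:low} we assume that
\begin{equation}\label{e:stand}
\tau_\psi\le\nu,\qquad\sigma_\psi\text{ is small in terms of }\gamma\text{ and }\kappa,\qquad\limsup_{x\to\infty}\ell(x)<\kappa\ \text{ if }\bta\in\Z^m.
\end{equation}
In particular $\liminf\ell(x)<2^{-\nu}\kappa$, and $\psi(x)\to0$.

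\subsection{Calm times and regular scales}
A time $t$ is \emph{calm} if $\psi_t(\gamma)\le\gamma$, that is, if $\ell(\gamma e^t)\le\gamma^\omega$. Then $\psi_t(x)\le\gamma$ for all $x\ge\gamma$. Put
\[
\Sigma(t,t')=\int_t^{t'}\min\{1,\psi_s(\gamma)/\gamma\}^m\,ds .
\]
The times in $[t,t']$ that are not calm have measure at most $\Sigma(t,t')$. Since $m\omega=d$,
\begin{equation}\label{e:Sigma}
\limsup_{t\to\infty}\Sigma(0,t)/t\le\gamma^{-d}\sigma_\psi .
\end{equation}

The following lemma plays the role of the regular scales of \cite{HLW}.

\begin{lemma}\label{l:scale}
Let $0<\eta<1/4$ and $\kappa'=\kappa/(1-2\eta)$. There are arbitrarily large $Q$ such that
\[
Q^{-\eta}\le\ell(Q)\le\kappa',\qquad\psi(x)\le(Q/x)^\omega\psi(Q)\quad(Q/2\le x\le Q).
\]
Unless $\ell(x)<\kappa'$ for all large $x$, we may take $\ell(Q)=\kappa'$.
\end{lemma}

\begin{proof}
The function $\ell$ is left-continuous and jumps only downwards. Suppose first that $\ell(x)\ge\kappa'$ for arbitrarily large $x$. Take a large $x_0$ with $\ell(x_0)<2^{-\nu}\kappa'$, and let $Q$ be the least $x>x_0$ with $\ell(x)\ge\kappa'$. Then $\ell(Q)=\kappa'$ and $Q>2x_0$, which gives the assertions.

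Otherwise take a large $x_1$ with $\ell(x_1)\ge x_1^{-\eta/2}$, and let $Q$ maximize $x\ell(x)$ on $(0,x_1]$. Then $Q\ge x_1^{1/2}$ and $\ell(Q)\ge\ell(x_1)\ge Q^{-\eta}$. The bound on $\psi(x)$ follows from maximality.
\end{proof}

\subsection{Safe cubes and exact cubes}
For a matrix $A$ and a time $t$, put
\[
\Gamma(A,t)=\big\{\big(e^{\nu t}(A\bq-\bp-\bta),\,e^{-t}\bq\big):(\bp,\bq)\in\Z^d\big\}.
\]
A \emph{cube of time $t$} is a set $P=\{A+e^{-\omega t}B:|B|\le1\}$. Its grid is $\Gamma_P=\Gamma(A,t)$, and $P$ is \emph{regular} if $\Gamma_P$ is. The cube of time $t+T$ centred at $A+e^{-\omega t}B$ has grid $g_Tu_B\Gamma_P$. We write $\lambda_k(P)$ for the value of $\lambda(\Gamma_P)$ when $\bta$ is replaced by $k\bta$.

\begin{definition}
Let $P'\subset P$ be cubes of times $t'>t$. We call $P'$ \emph{$\eta$-safe} in $P$ if
\[
\|A\bq-\bta\|\ge(1-\eta)\psi(|\bq|)\qquad\text{for all }A\in P'\text{ and }\gamma e^t<|\bq|\le\gamma e^{t'}.
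\]
We call it \emph{$\eta$-exact} if, in addition, every $A\in P'$ satisfies $\|A\bq-\bta\|<\psi(|\bq|)$ for some $\bq$ in this range.
\end{definition}

In terms of $\Gamma_P$, we are comparing $|\bx+B\by|$ with $\psi_t(|\by|)$ for the points of height in $(\gamma,\gamma e^{t'-t}]$.

\subsection{Main propositions}

\begin{proposition}\label{p:step}
Let $P$ be a regular cube whose time $t$ is calm, and let $t'\ge t+T_0$.
\begin{enumerate}
\item[(a)] If $\Sigma(t,t')\le1$, then $P$ contains disjoint regular $0$-safe cubes $P'$ of time $t'$ that fill a proportion $\gg1$ of its volume.
\item[(b)] If $\bta\notin\Z^m$, then $P$ contains at least one such cube, whatever the value of $\Sigma(t,t')$.
\end{enumerate}
In both cases, given $k$ with $k\bta\notin\Z^m$, we may also require $\lambda_k(P')\ge\min\{\delta_0,2\lambda_k(P)\}$.
\end{proposition}

\begin{proposition}\label{p:exact}
Let $\eta>0$ be small and put $a=\gamma^{-d}\sigma_\psi+\eta$. There are $k\in\N$ and arbitrarily large calm times $t<t'$ with $t'-t\ll at$ such that every regular cube $P$ of time $t$ contains a regular $4\eta$-exact cube of time $t'$. If $m=n=1$ and $\bta\notin\Q$, this is asserted only when $\lambda_k(P)\ge\delta_0$.
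\end{proposition}

\section{Proof of Proposition \ref{p:step}}\label{s:step}

Put $T=t'-t$.

\subsection{Part (a)}
Let $B$ be uniformly distributed in $\{|B|\le1/2\}$. We estimate the probability that some point of $\Gamma_P$ satisfies
\begin{equation}\label{e:bad}
\gamma<|\by|\le\gamma e^T,\qquad|\bx+B\by|<2\psi_t(|\by|).
\end{equation}
Here $\psi_t(|\by|)\le\gamma$, so regularity forces $|\by|\ge\delta_0/n$ and $|\bx|\ll|\by|$. There are $O(H^d)$ such points with height in $[H,2H]$. By \eqref{e:prob} and monotonicity, the probability is
\[
\ll\int_\gamma^{\gamma e^T}x^{n-1}\psi_t(x)^m\,dx=\gamma^d\int_t^{t'}(\psi_s(\gamma)/\gamma)^m\,ds .
\]
For every $s\in[t,t']$ the interval $[s-2,s]$ contains a calm time, so $\psi_s(\gamma)\le e^{2\nu}\gamma$. The probability is therefore $O(\gamma^d)$.

Apply Lemma \ref{l:reg} to the lattice and to the grids with shifts $\bta$ and $k\bta$. For at least half of the matrices $B$, the corresponding cube $P'$ of time $t'$ is regular, satisfies the bound on $\lambda_k$, and \eqref{e:bad} has no solution.

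For such $B$ and $\gamma<|\by|\le\gamma e^T$, regularity of $P'$ gives $|\bx+B\by|\ge\delta_0e^{-\nu T}$. Across $P'$ this quantity changes by at most $n\gamma e^{-\nu T}$, which is less than half its value. Hence $P'$ is $0$-safe. A maximal $3e^{-\omega T}$-separated set of these $B$ gives the required family.

\subsection{Part (b)}
Take $\xi$ and $B_0$ from Lemma \ref{l:xi} for the grids with shifts $\bta$ and $k\bta$. After applying $u_{B_0}$, use Lemma \ref{l:exit} with the dual vector $(\xi_x,0)$, with $r=1/10$, $S=T$ and a small constant $\delta$. We obtain a regular cube $P'\subset P$ of time $t'$ that satisfies the bound on $\lambda_k$. On this cube $|\xi_y-B^T\xi_x|\ll e^{-T}$. By \eqref{e:dual}, every point of $\Gamma_P$ of height at most $\gamma e^T$ has $|\bx+B\by|\gg1$ there. Since $t$ is calm and $\gamma$ is small, $P'$ is $0$-safe.\qed

\section{Proof of Proposition \ref{p:exact}: non-integral shifts}\label{s:non}

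The following choices are used in this section and the next. Let $\ve>0$ be a small constant multiple of $\eta$. Take $Q$ from Lemma \ref{l:scale}, large in terms of all other parameters. By \eqref{e:Sigma} there is a calm time $t$ between $(1-2a)\log Q$ and $(1-a)\log Q$. Put
\[
H=Qe^{-t}\in[Q^a,Q^{2a}],\qquad\rho=\psi_t(H)=\ell(Q)H^{-\nu}.
\]
Then
\begin{equation}\label{e:rho}
H^{-\omega}\le\rho\le H^{-\nu},\qquad\psi_t(x)\le(H/x)^\omega\rho\quad(H/2\le x\le H).
\end{equation}
Again by \eqref{e:Sigma}, every subinterval of $[0,2\log Q]$ of length $2\log H$ contains a calm time. We shall find $t'=t+O(\log H)$, which is less than $2\log Q$ since $a$ is small.

Now let $\bta\notin\Z^m$. Take $\xi$ and $B_0$ from Lemma \ref{l:xi} for the shifts $\bta$ and $k\bta$, where $k=1$ except in the irrational case of Section \ref{ss:11}. Put $\Gamma=u_{B_0}\Gamma_P$, with lattice $\Lambda$. Changing the sign of $\xi$ if necessary, we have a primitive vector $\xi=(\xi_x,0)\in\Lambda^*$ with
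\[
|\xi|\asymp1,\qquad\langle\xi,\Gamma\rangle=\beta+\Z,\qquad1\ll\beta\le1/2 .
\]
Define
\[
F(B)=\inf\Big\{\frac{|\bx+B\by|}{\psi_t(|\by|)}:(\bx,\by)\in\Gamma,\ |\by|>\gamma\Big\}.
\]

\subsection{Reduction to a rational subspace}

\begin{lemma}\label{l:close}
It suffices to find a primitive $\zeta\in\Lambda^*$ and a matrix $B_1$ with $|B_1|\le1/10$ such that
\[
B_1^T\zeta_x=\zeta_y,\qquad\varphi(\zeta,\Gamma)\ge\beta/4,\qquad|\zeta|\le H^{\omega+3},\qquad1-3\eta\le F(B_1)\le1-\eta .
\]
\end{lemma}

\begin{proof}
Put $f=H^{-\omega-4}$. Choose a calm time $t+S_1$ with $e^{-\nu S_1}\le f$ and $S_1\ll\log H$. Then $\psi_t(x)\le f$ for $x\ge e^{S_1}$. Apply Lemma \ref{l:exit} to $u_{B_1}\Gamma$, with $r=fe^{-S_1}/H$ and a small constant $\delta$. We can take $S\ll\log H$, independent of $P$, such that $t'=t+S$ is calm and $\gamma e^S\ge e^{S_1}$. This gives a regular cube $P'\subset P$ of time $t'$. In the coordinates of $\Gamma$, its points $B$ satisfy
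\[
|B-B_1|\le r,\qquad|\zeta_y-B^T\zeta_x|\ll e^{-S}.
\]
By \eqref{e:dual}, all points of $\Gamma$ of height at most $\gamma e^S$ have $|\bx+B\by|\ge f$. At $B_1$ this holds for all heights. So heights above $e^{S_1}$ give ratios at least $1$. For heights up to $e^{S_1}$, passing from $B_1$ to $B$ multiplies $|\bx+B\by|$ by $1+O(1/H)$. Hence $P'$ is $4\eta$-exact.
\end{proof}

\subsection{The case $m\ge2$}
Choose $v=(\bx,\by)\in\Gamma$ with $|\bx|\ll1$ and $H/2\le|\by|\le H$. Let $\mathbf e\in\R^m$ be a unit vector orthogonal to $\xi_x$, and let $R$ be a large constant.

For $\zeta\in\Lambda^*$, both $\zeta_y$ and $\mathbf e\cdot\zeta_x$ depend only on the class of $\zeta$ in $\Lambda^*/\Z\xi$, a lattice of rank at least $2$. Take a vector of $\Lambda^*$ within $O(1)$ of $(R\mathbf e,0)$, and let $\zeta_1$ represent the primitive class in its direction. Choose $\zeta_2$ so that $\xi,\zeta_1,\zeta_2$ extend to a basis of $\Lambda^*$. We may take $|\zeta_1|,|\zeta_2|\ll_R1$.

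The vectors $\zeta=j\xi+\lceil H^{\omega+1}\rceil\zeta_1+\zeta_2$, $j\in\Z$, are primitive. Two consecutive values of $j$ give $|\langle\zeta,v\rangle|\le|\langle\xi,v\rangle|\ll1$, and for one of them the phase is at least $\beta/2$. Fix this $\zeta$. It satisfies
\[
|\zeta|\ll_RH^{\omega+2},\qquad|\mathbf e\cdot\zeta_x|\gg_RH^{\omega+1},\qquad|\zeta_y|\ll|\mathbf e\cdot\zeta_x|/R .
\]
Put
\[
B'=\frac{\mathbf e\,\zeta_y^T}{\mathbf e\cdot\zeta_x},\qquad B''=B'-\frac{\mathbf w\,\by^T}{\by\cdot\by},
\]
where $\mathbf w$ is the component of $\bx+B'\by$ orthogonal to $\zeta_x$. Both matrices have norm $O(1/R+1/H)$, and both lie in the affine space $\{B:B^T\zeta_x=\zeta_y\}$.

Since $B'^T\xi_x=0$, inequality \eqref{e:dual} for $\xi$ gives $F(B')\gg1/\gamma$, so $F(B')\ge1$. The vector $\bx+B''\by$ is parallel to $\zeta_x$, and its scalar product with $\zeta_x$ is $\langle\zeta,v\rangle$. Its norm is therefore $O_R(H^{-\omega-1})$, and \eqref{e:rho} gives $F(B'')\le1/2$.

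On the segment from $B'$ to $B''$, inequality \eqref{e:dual} for $\zeta$ bounds all the numerators in $F$ below by a positive number. As $\psi\to0$, only finitely many points of $\Gamma$ affect $\min\{F,1\}$ there, so this function is continuous. Hence $F(B_1)=1-2\eta$ for some $B_1$ on the segment, and Lemma \ref{l:close} applies.

\subsection{The case $m=1$: a criterion}
Put $b=\beta/\xi_x$. Every point $(x,\by)$ of $\Gamma$ has $|x|\ge|b|\asymp1$. The points with $x=b$ form a translate of $\Lambda\cap\xi^\perp$, a lattice in $\{0\}\times\R^n$ with a bounded basis.

We claim that it suffices to find $v=(b,\by)\in\Gamma$ and a primitive $\zeta\in\Lambda^*$ such that, with $\beta'=|\langle\zeta,v\rangle|$,
\begin{gather}
\by=Hf_1+O_\ve(1),\qquad|\by|\le H,\qquad0<|\zeta_y|_1\le(1+O(\ve))|\zeta_y\cdot f_1|,\label{e:c1}\\
\beta/4\le\beta'\le\beta,\qquad\beta'|b|/|\zeta_y|_1=(1-2\eta+O(\ve))\rho H.\label{e:c2}
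\end{gather}
Indeed, $|\zeta_xb+\zeta_y\cdot\by|\le1/2$ and $|\zeta_y|\gg1$, so $|\zeta_xb|=(1+O(\ve))|\zeta_y|_1H$. With $B_1=\zeta_y^T/\zeta_x$ this gives
\[
|B_1|_1=(1+O(\ve))|b|/H,\qquad\beta'/|\zeta_x|=(1-2\eta+O(\ve))\rho .
\]
In particular $|\zeta|\ll H^\omega$. As $\beta'\le1/2$, the phase of $\zeta$ is $\beta'$. So every $(x',\by')\in\Gamma$ satisfies both
\[
|x'+B_1\by'|\ge\beta'/|\zeta_x|\qquad\text{and}\qquad|x'+B_1\by'|\ge|b|\big(1-(1+O(\ve))|\by'|/H\big),
\]
with equality in the first bound at $v$.

Let $C_0$ be a large constant. For heights in $(\gamma,H/2]$ the second bound is $\gg1$, while $\psi_t\le\gamma$. For heights in $[H/2,(1-C_0\ve)H]$ it is $\gg\ve$, while $\psi_t\ll1/H$. For larger heights $\psi_t\le(1+O(\ve))\rho$ by \eqref{e:rho}, and we use the first bound. Since $\psi_t(|\by|)\ge\rho$, we conclude that $F(B_1)=1-2\eta+O(\ve)$. The claim follows from Lemma \ref{l:close}.

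\subsection{The case $m=1$, $n\ge2$}
Fix any $v$ as in \eqref{e:c1}. The map $\zeta\mapsto\zeta_y$ identifies $\Lambda^*/\Z\xi$ with a lattice $\Lambda'\subset\R^n$ of covolume $\asymp1$ with a bounded basis. The formula $\chi(\zeta_y)=\langle\zeta,v\rangle/\beta\bmod1$ defines a homomorphism $\Lambda'\to\R/\Z$. Every primitive $\bz\in\Lambda'$ has a primitive lift $\zeta$ with
\[
\beta'=\beta(1-\|\chi(\bz)\|)\in[\beta/2,\beta].
\]
Choose $\bz_1,\bz_2$ of norm $O_\ve(1)$ that extend to a basis of $\Lambda'$, with $\bz_1$ at an angle at most $\ve$ from $f_1$. By Dirichlet's theorem there is $1\le p\le1/\ve$ with $\|p\chi(\bz_1)\|\le\ve$.

The vectors $\bz=\bz_2+jp\bz_1$ are primitive, and they satisfy \eqref{e:c1} for $j\ge j_0(\ve)$. Along this sequence the quantity $\beta'|b|/|\bz|_1$ starts at a value $\gg_\ve1$ and tends to $0$. If $j_0$ is large, consecutive values have ratio $1+O(\ve)$. Since $\rho H\le H^{1-n}$ is arbitrarily small, some $j$ satisfies \eqref{e:c2}.

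\subsection{The case $m=n=1$}\label{ss:11}
Take a bounded basis $w_1,w_2$ of $\Lambda$ with $\langle\xi,w_1\rangle=1$ and $w_2=(0,|\xi_x|)$. The points of $\Gamma$ with $x=b$ are $v=\beta w_1+hw_2$, where $h$ runs over a coset of $\Z$. Given coprime integers $X$ and $Y\ge1$, define a primitive $\zeta$ by $\langle\zeta,w_1\rangle=X$ and $\langle\zeta,w_2\rangle=-Y$. Then $|b|/|\zeta_y|=\beta/Y$. Put
\[
\alpha=h/\beta,\qquad s=X-Y\alpha,\qquad\Upsilon=\frac{\beta^2}{2(1-2\eta)\ell(Q)}.
\]
Here $\Upsilon\ge2$ because $\kappa$ is small. As $\langle\zeta,v\rangle=\beta s$ and $\rho H=\ell(Q)$, condition \eqref{e:c2} follows from
\begin{equation}\label{e:XY}
1/4\le s\le1,\qquad Y=(1+O(\ve))\,2s\Upsilon .
\end{equation}
The solvability of \eqref{e:XY} in coprime integers depends only on $\alpha\bmod1$.

\medskip\noindent{\bf Case 1: $\bta\notin\Q$.}
Let $M$ be large in terms of $\ve$, and take $k=M!$. Since $\lambda_k(P)\ge\delta_0$, the choice of $\xi$ gives $\|M!\beta\|\gg1$. By Dirichlet's theorem some $j\le M$ has $1/M!\ll\|j\beta\|\le1/M$. So there is $K_M$ such that any $K_M$ consecutive multiples of $\beta$ are $1/M$-dense modulo $1$. Given $\alpha^*\in[0,1]$, we can therefore find $h$ and $i\in\Z$ with $|h-\beta(i+\alpha^*)|\le1/M$ and with $v$ as in \eqref{e:c1}. In other words, $\alpha\bmod1$ can be prescribed up to $O(1/M)$.

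Suppose that $\Upsilon$ exceeds a large number $\Upsilon_0(\ve)$. Take $\alpha\in[\ve,2\ve]$ modulo $1$. By the prime number theorem there is a prime $X\in[\alpha\Upsilon,(1+\ve)\alpha\Upsilon]$. One of the two integers nearest to $(X-\frac12)/\alpha$ is coprime to $X$; call it $Y$. Then $s=\frac12+O(\ve)$, and \eqref{e:XY} holds.

If $\Upsilon\le\Upsilon_0(\ve)$, take $X=1$ and $Y=\lceil\Upsilon\rceil$. Then $Y/2\Upsilon\in[1/2,3/4]$, and we prescribe $\alpha$ so that $s=Y/2\Upsilon+O(Y/M)$. Again \eqref{e:XY} holds.

\medskip\noindent{\bf Case 2: $\bta\in\Q$ and $\ell(Q)=\kappa'$.}
Let $N$ be the denominator of $\bta$. Then $p=N\beta$ and $Nh$ are integers, and $\kappa=1/(N^3J)$ with $J\in\N$. Take
\[
Y=2\Upsilon=p^2NJ,\qquad X=1+Y\alpha=1+pNJ\cdot Nh .
\]
These integers are coprime and $s=1$, so \eqref{e:XY} holds.

\section{Proof of Proposition \ref{p:exact}: the remaining rational shifts}\label{s:rat}

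By Lemma \ref{l:scale} and \eqref{e:stand}, it remains to treat the following situation: $\ell(x)<2\kappa$ for all large $x$, the shift $\bta$ is rational with denominator $N$, and either $N=1$ or $d=2$. All large times are now calm. Constants in this section may depend on $N$.

Let $G=\mathrm{SL}_d(\R)$, and let $\mathcal X$ be the space of grids $\Lambda+w/N$ with $w\in\Lambda$ primitive. It contains all $\Gamma(A,t)$, and it is the quotient of $G$ by a subgroup of finite index in $\mathrm{SL}_d(\Z)$. The regular grids form a compact subset of $\mathcal X$, and $\lambda$ is bounded below on compact sets. Let $U^+=\{u_B\}$, let $U^-$ be its transpose, and let $Z$ be the identity component of the block diagonal subgroup, which commutes with $g_t$.

\subsection{Joining orbits}
We recall a standard consequence of mixing. Given a compact $K\subset\mathcal X$ and a neighbourhood $O$ of $I$ in $G$, there is $T_1>0$ such that for all $x,y\in K$,
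\begin{equation}\label{e:glue}
g_{T_1}u^+x=u^-zy\qquad\text{for some }u^\pm\in U^\pm\cap O,\ z\in Z\cap O .
\end{equation}
Indeed, cover $K$ by finitely many small balls. The Howe--Moore theorem gives $T_1$ such that $g_{T_1}hx=h'y$ with $h,h'$ close to $I$. Near $I$ we have $G=U^-ZU^+=U^+U^-Z$. Move the $U^-Z$-factor of $h$ to the right-hand side, and then the $U^+$-factor of the right-hand side to the left. Neither conjugation expands, and \eqref{e:glue} follows.

The error $z$ is not contracted by the flow, and making it small by mixing alone would force the orbit into larger and larger compact sets. The next lemma removes it inside a fixed compact set. For related results on bounded orbits with prescribed limit points, see \cite{EKR}.

\begin{lemma}\label{l:join}
For every compact $K\subset\mathcal X$ there is a compact $K'$ with the following property. Let $x\in K$, let $g_{-s}y\in K$ for all $s\ge0$, and let $S$ be large. Then there is $B$ with $|B|\le1/2$ such that $g_su_Bx\in K'$ for $0\le s\le S$, and $g_Su_Bx=hy$ with $h\in U^-Z$. Here $h\to I$ as $S\to\infty$, uniformly in $x$ and $y$.
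\end{lemma}

\begin{proof}
\emph{Step 1: compact tori.} Let $\mathbb K$ be a totally real field of degree $d$ whose Galois closure $\mathbb E$ has group $S_d$. Let $\mathbb K'$ be the subfield of degree $d$ of the $p$-th cyclotomic field, where the prime $p\equiv1\pmod{2d}$ is unramified in $\mathbb E$. Then $\mathbb K'$ is totally real and Galois, and $\mathbb K'\cap\mathbb E=\Q$.

Let $D$ be the group of positive diagonal matrices in $G$. Choose $x_1\in\mathcal X$ above the normalized Minkowski lattice of the integers of $\mathbb K'$, and $x_2=\dots=x_l$ above that of $\mathbb K$. The orbits $Dx_i$ are compact. The entries of any element of $D$ fixing $x_i$ are the conjugates of a unit of the corresponding field.

The closure of $\{(g_{t_1}x_1,\dots,g_{t_l}x_l):\sum t_i=0\}$ is a subtorus of $\prod Dx_i$. Let $V$ be its Lie algebra. It is spanned by vectors $b=(b_1,\dots,b_l)$ with $e^{b_i}x_i=x_i$ for all $i$. We claim that, for suitable $l\ge2$ and $W_i\in Z$, the map
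\[
V\to\operatorname{Lie}Z,\qquad b\mapsto\textstyle\sum_iW_ib_iW_i^{-1}
\]
is onto.

The closure of $\{g_tx_2\}$ is a torus. Its Lie algebra contains the logarithm $b^*$ of a totally positive unit different from $1$. This unit generates $\mathbb K$, so the entries of $b^*$ are distinct. Hence the differences $Wb^*W^{-1}-b^*$, $W\in Z$, span $\mathfrak{sl}_m\oplus\mathfrak{sl}_n$. The space $V$ contains every vector with $b^*$ and $-b^*$ in two of the places $2,\dots,l$ and zeros elsewhere. So we can choose $l$ and the $W_i$ such that the image contains $\mathfrak{sl}_m\oplus\mathfrak{sl}_n$.

Let $\operatorname{tr}_m$ denote the trace of the upper block. One of the spanning vectors of $V$ has $\operatorname{tr}_mb_1\ne0$. If $\sum_i\operatorname{tr}_mb_i=0$ for this vector, then $\exp(\operatorname{tr}_mb_1)$ is a positive unit in $\mathbb K'\cap\mathbb E=\Q$. It then equals $1$, a contradiction. This proves the claim.

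\emph{Step 2: cancelling the errors.} Put $W_0=W_{l+1}=I$ and $w_i=W_i^{-1}W_{i+1}$. By Step 1 and the implicit function theorem, whenever $z_0,\dots,z_l\in Z$ are close enough to $w_0,\dots,w_l$, there is $b\in V$ with $|b|\le1$ and
\begin{equation}\label{e:hol}
z_0e^{b_1}z_1\cdots e^{b_l}z_l=I .
\end{equation}
Put $x_0=x$ and $x_{l+1}=y$. The points $x_i$ and $w_ig_{-R}x_{i+1}$, for $R\ge0$, lie in a fixed compact set. So \eqref{e:glue} gives a fixed $T_1$ such that, with $R=S/(l+1)-T_1$,
\[
g_{T_1}u_i^+x_i=u_i^-z_ig_{-R}x_{i+1}\qquad(0\le i\le l),
\]
where $u_i^\pm$ is close to $I$ and $z_i$ is close to $w_i$. Choose $b$ as in \eqref{e:hol}. By the definition of $V$, there are $t_i$ with $|t_i|\le R/2$ and $\sum t_i=0$ such that $g_{t_i}x_i$ is within $o(1)$ of $e^{b_i}x_i$, uniformly in $b$. Put $t_{l+1}=0$, $b_{l+1}=0$, $a_0=I$ and $a_{i+1}=a_iz_ie^{b_{i+1}}$. The $a_i$ are bounded and $a_{l+1}=I$.

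\emph{Step 3: the orbit.} Start at $x$, and suppose that we have reached $h_ia_ix_i$ with $h_i=I+o(1)$. Apply $a_iu_i^+a_i^{-1}\in U^+$ and then a correction of size $o(1)$ in $U^+$. This gives $h_i'a_iu_i^+x_i$, with $h'_i=I+o(1)$ in $U^-Z$. Flow for the time $T_1+R+t_{i+1}$. The flow contracts $u_i^-$ and does not expand $h_i'$, so we stay in a fixed compact set and reach $h_{i+1}a_{i+1}x_{i+1}$ with $h_{i+1}=I+o(1)$.

After $l+1$ such legs, of total length $S$, a last correction in $U^+$ brings us to $hy$ with $h\in U^-Z$. Conjugate all the elements of $U^+$ used back to time $0$, and let $u_B$ be their product. Then $u_B=u_0^++o(1)$. At each time the orbit of $u_Bx$ differs from the path above by a bounded element of $U^+$, which proves the lemma.
\end{proof}

\subsection{A grid with one prescribed approximation}

\begin{lemma}\label{l:model}
There are $\delta>0$ and a compact $K\subset\mathcal X$ with the following property. For every $c=e^{-\nu T}\in(0,1)$ there are $y\in\mathcal X$ and $v\in y$, with first component of norm $c$ and height $1$, such that:
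\begin{enumerate}
\item[(i)] $g_sy\in K$ for all $s\le0$ and all $s\ge T$;
\item[(ii)] no point of $y\setminus\Z v$ lies in $\mathcal B=\{|\bx|\le\delta,\ |\by|\le3\}\cup\{|\bx|\le3c,\ |\by|\le\delta e^T\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\noindent{\bf Case 1: $d=2$.} By Hall's theorem \cite{Hall}, we can write $1/(N^2c)=j+\alpha+\alpha'$, where $j\in\Z$ and $\alpha,\alpha'\in(0,1)$ are irrational with all partial quotients at most $4$. Let $\Lambda$ be the unimodular lattice of points
\[
\big(Nc(p-(j+\alpha)q),\ N(p+\alpha'q)\big),\qquad(p,q)\in\Z^2 .
\]
Put $v=(c,1)$ and $y=\Lambda+v\subset N^{-1}\Lambda$. For $q\ne0$, the numbers $p-(j+\alpha)q$ and $p+\alpha'q$ have modulus at least $1/(6|q|)$, and they differ by $|q|/(N^2c)$. So the product of the coordinates of any point of $N^{-1}\Lambda\setminus\Z v$ has modulus at least $1/(12N^2)$. Both assertions follow.

\smallskip\noindent{\bf Case 2: $d\ge3$ and $N=1$.} Let $v_0=(ce_1,f_1)$. In unimodular coordinates with $v_0$ as first basis vector, consider the lattices
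\[
\{(j+\mathbf w\cdot\mathbf k,\ g\mathbf k):j\in\Z,\ \mathbf k\in\Z^{d-1}\},\qquad\mathbf w\in[0,1]^{d-1},\ g\in\mathrm{SL}_{d-1}(\R).
\]
Average over $\mathbf w$, and then apply Siegel's mean value theorem \cite{Sie} in dimension $d-1$. The mean number of points in $2\mathcal B\setminus\Z v_0$ is $\operatorname{vol}(2\mathcal B)\ll\delta$. For small $\delta$, some such lattice $y_0$ therefore has none. In particular $\lambda(y_0)\ge\delta$ and $\lambda(g_Ty_0)\ge\delta$.

Use \eqref{e:glue} to join $g_Ty_0$ to a point with bounded orbit. This gives $u^+$ close to $I$ such that $y_1=g_{-T}u^+g_Ty_0$ satisfies (i) for $s\ge T$. Next join a point with bounded orbit to $y_1$. This gives $u^-z$ close to $I$ such that $y_2=u^-zy_1$ satisfies all of (i).

Thus $y_2=hy_0$, where $h$ and $g_Thg_{-T}$ lie in a prescribed small neighbourhood of $I$. So $hv_0=(c\bx,\by)$ with $\bx$ close to $e_1$ and $\by$ close to $f_1$. As $d\ge3$, a diagonal element of $G$ close to $I$ restores the norms $c$ and $1$. (Higher rank is used for a similar purpose in \cite{Kl26}.) Property (i) persists after enlarging $K$, and (ii) holds because $y_0\setminus\Z v_0$ avoids $2\mathcal B$.
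\end{proof}

\subsection{Conclusion}
Keep $\ve,Q,t,H$ from Section \ref{s:non}. Put
\[
t_1=\log Q-\ve,\qquad c=e^{-\nu T}=(1-2\eta)e^{\nu t_1}\psi(Q),
\]
so that $T\ll\log H$. Take $y$ and $v$ from Lemma \ref{l:model}, and join $\Gamma_P$ to $y$ by Lemma \ref{l:join} with $S=t_1-t$. Follow the orbit for a further time $T+\log H$. It ends in a fixed compact set, so Lemma \ref{l:reg} gives a regular cube $P'\subset P$ of time $t'=t_1+T+\log H+O(1)$, with $t'$ independent of $P$.

Let $A\in P'$. For $s\in[t,t_1]\cup[t_1+T,t']$, the grid $\Gamma(A,s)$ lies in a fixed compact set. Hence its points of height $\gamma$ have $|\bx|>\gamma\ge\psi_s(\gamma)$. This settles all $\bq$ with $|\bq|=\gamma e^s$ for these $s$.

The other $\bq$ correspond to the points of $\Gamma(A,t_1)$ with height in $(\gamma,\gamma e^T]$. We have $\Gamma(A,t_1)=h_Ay$, where $h_A$ and $g_Th_Ag_{-T}$ are $I+o(1)$ as $Q\to\infty$. By (ii), a point outside $\Z h_Av$ has $|\bx|\ge\delta/2\ge\gamma$ if its height is at most $2$, and $|\bx|\ge2c\ge\psi_{t_1}(2)$ otherwise. In both cases $|\bx|\ge\psi_{t_1}(|\by|)$.

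The point $h_Av$ has $|\bx|=c(1+o(1))$ and $|\by|=1+o(1)$. By Lemma \ref{l:scale}, its ratio $|\bx|/\psi_{t_1}(|\by|)$ is $1-2\eta+O(\ve)$. Its non-zero multiples have ratios at least as large. Hence $P'$ is $4\eta$-exact, and Proposition \ref{p:exact} is proved.\qed

\section{Completion of the proof: the lower bound}\label{s:low}

We build a Cantor set from cubes whose grids return to a compact set, as in \cite{KM96}, with long steps in the spirit of \cite{Sim}. By Lemma \ref{l:reg} there is a regular cube of some large calm time $t_0'$. Let $\eta_j\to0$ be small positive numbers.

Suppose that we have finitely many disjoint regular cubes of a calm time $t'_{j-1}$. Take $k_j,t_j,t'_j$ from Proposition \ref{p:exact} with $\eta=\eta_j$, where $t_j\ge(j+1)t'_{j-1}$ is very large. Choose a maximal $T_0$-separated set of calm times in $[t'_{j-1},t_j]$ that contains both endpoints. It divides the interval into \emph{steps} $[s,s']$. By maximality,
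\begin{equation}\label{e:gap}
s'-s\le\Sigma(s,s')+2T_0 ,
\end{equation}
and so $s'\le2s$ by \eqref{e:Sigma}. As long as possible, merge two adjacent steps whose union $[s,s']$ satisfies $\Sigma(s,s')\le1$ and $s'\le2s$.

On each resulting step, apply Proposition \ref{p:step}(a) to every cube if $\Sigma(s,s')\le1$, and Proposition \ref{p:step}(b) otherwise. A step of the second kind was never merged, so it satisfies \eqref{e:gap}. It does not occur when $\bta\in\Z^m$, because then all large times are calm and the integrand in $\Sigma$ is less than $1/(2T_0)$. In either case the children fill a proportion at least $\exp(-O(1+\Sigma(s,s')))$ of their parent.

If $m=n=1$ and $\bta\notin\Q$, we use Proposition \ref{p:step} with $k=k_j$. There are at least $\log_2(t_j/t'_{j-1})$ steps, so for large $t_j$ all cubes of time $t_j$ have $\lambda_{k_j}\ge\delta_0$. In all cases we finish the stage by choosing a regular $4\eta_j$-exact cube of time $t'_j$ in each cube of time $t_j$.

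Let $\mathcal K$ be the limit set. The ranges $(\gamma e^s,\gamma e^{s'}]$ of consecutive generations cover all large heights. Since $\eta_j\to0$ and each stage supplies a solution of $\|A\bq-\bta\|<\psi(|\bq|)$, we have $\mathcal K\subset\Exact_{m,n}(\psi,\bta)$.

Let $s_0<s_1<\cdots$ be the times of all generations, so that $s_{i+1}\le2s_i$. Define a probability measure $\mu$ on $\mathcal K$ by dividing the mass of each cube equally among its children. Let $\Delta_i$ be the largest ratio of mass to volume among the cubes of time $s_i$. No two adjacent steps of a stage can be merged, so the number of steps up to time $s_i$ is $O(\Sigma(0,s_i)+\log s_i)$. Therefore
\[
\log\Delta_i\ll\log\Delta_0+\Sigma(0,s_i)+\log s_i+\sum_{t_j<s_i}(t_j'-t_j)\ll(\gamma^{-d}\sigma_\psi+o(1))s_i .
\]
Let $e^{-\omega s_{i+1}}\le r<e^{-\omega s_i}$. The cubes of time $s_{i+1}$ that meet a ball of radius $r$ are disjoint and lie in the concentric ball of radius $3r$. So the ball has mass at most
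\[
(6r)^{mn}\Delta_{i+1}\le r^{mn-C\sigma_\psi-o(1)}.
\]
The mass distribution principle gives $\hdim\mathcal K\ge mn-C\sigma_\psi$. This is the right-hand inequality in \eqref{e:main}.

\section{Completion of the proof: the upper bound}\label{s:up}

We now drop \eqref{e:stand}. The proof below combines a contraction inequality of the kind used in \cite{KKLM} with the usual quasi-independence argument for limsup sets \cite{BDV}.

\begin{proposition}\label{p:up}
There is $c_0=c_0(m,n)>0$ such that, for every $\bta$ and every non-increasing $\psi$, the complement of $W_{m,n}(\psi/2,\bta)$ has dimension at most $mn-c_0\sigma_\psi$.
\end{proposition}

\begin{proof}
We may assume that $\sigma_\psi>0$. Replacing $\psi(q)$ by $\min\{\psi(q),q^{-\nu}\}$, we may also assume that $\ell\le1$. It suffices to treat, for each $Q_0$, the set $\mathcal F$ of matrices in the unit cube with $\|A\bq-\bta\|\ge\psi(|\bq|)/2$ for all $|\bq|\ge Q_0$.

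Put $t_i=i\omega^{-1}\log2$. To a dyadic cube $P$ of generation $i$, with side $2^{-i}$ and centre $A$, attach the lattice $\Lambda_P=g_{t_i}u_A\Z^d$ and the number $V(P)=\lambda(\Lambda_P)^{-\alpha_0/2}$. By \eqref{e:mono}, Proposition \ref{p:KM} applies to the box $|B|\le1/2$ with $\varrho\asymp\min\{1,e^{T/d^2}\lambda(\Lambda_P)\}$. Integrating its conclusion, we find $C_1,c_1>0$ such that the average of $V$ over the subcubes of $P$ of generation $i+j$ is at most
\[
C_1\big(1+2^{-c_1j}V(P)\big).
\]
Call $P$ \emph{tame} if $V(P)\le4C_1$. For $j$ at least a constant $j_0$, this average is at most $2C_1$ if $P$ is tame, and at most $V(P)/2$ otherwise. In the first case at least half of the subcubes are tame.

The lattice of a tame cube has a bounded basis. So there is a constant $R$ such that each tame cube of generation $i$ admits $(\bp,\bq)$, with $e^{t_i}\le|\bq|\le Re^{t_i}$, for which $A\bq-\bp-\bta$ vanishes somewhere in the middle half of the cube. Fix one such pair for each tame cube, and put $\ell_i=\psi_{t_i}(R)\le1$. The \emph{slab} on which $|A\bq-\bp-\bta|<\psi(Re^{t_i})/4$ fills a proportion $\asymp\ell_i^m$ of the cube.

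By monotonicity, $\limsup_{I\to\infty}I^{-1}\sum_{i<I}\ell_i^m\gg\sigma_\psi$. Let $M\ge j_0$ be a large constant. Choose $I_0<I_1<\cdots$ with $e^{t_{I_0}}\ge Q_0$ and
\[
M\le\sum_{I_k\le i<I_{k+1}}\ell_i^m\le M+1 .
\]
Then $\limsup k/I_k\gg\sigma_\psi$.

Let $P$ be a tame cube of generation $I_k$. Consider the indices $i$ with
\[
I_k+j_0\le i<I_{k+1},\qquad\ell_i\ge4nR\,2^{i-I_{k+1}}.
\]
The omitted indices contribute $O(1)$ to the sum above, so the remaining sum $M'$ is at least $1$. For each such $i$, let $E_i$ be the union of the slabs of the tame subcubes of $P$ of generation $i$. With $\mathbb P$ the normalized volume on $P$, we have $\mathbb P(E_i)\asymp\ell_i^m$.

For $i'\ge i$, the cubes of generation $i'$ that meet $E_i$ fill a proportion $O((\ell_i+2^{i-i'})^m)$ of $P$. Hence
\[
\mathbb P(E_i\cap E_{i'})\ll(\ell_i^m+2^{m(i-i')})\,\ell_{i'}^m .
\]
The Cauchy--Schwarz inequality gives $\mathbb P(\bigcup E_i)\gg M'^2/(M'^2+M')\gg1$. By the lower bound on $\ell_i$, a cube of generation $I_{k+1}$ that meets $E_i$ is disjoint from $\mathcal F$. So a proportion $c_2\gg1$ of the subcubes of $P$ of that generation miss $\mathcal F$.

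Give a cube the weight $1+c_2V(P)/(4C_1)$ if it meets $\mathcal F$, and $0$ otherwise. Let $P$ be a cube of generation $I_k$ that meets $\mathcal F$. The average weight of its subcubes of generation $I_{k+1}$ is at most $1-c_2/2$ if $P$ is tame, and at most $1+c_2V(P)/(8C_1)$ otherwise. In both cases it is at most $1-c_2/4$ times the weight of $P$.

It follows that $\mathcal F$ meets $O_{I_0}\big(2^{mnI_k}(1-c_2/4)^k\big)$ cubes of generation $I_k$. Since $\limsup k/I_k\gg\sigma_\psi$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} and Corollary \ref{c:hall}]
The right-hand inequality in \eqref{e:main} was proved in Section \ref{s:low}. The left-hand one is trivial if $\sigma_\psi=0$. If $\sigma_\psi>0$, then $\tau_\psi\le\nu$ and $\hdim W_{m,n}(\psi,\bta)=mn$, so it follows from Proposition \ref{p:up}.

For the corollary take $\psi(q)=\epsilon q^{-\nu}$, so that $\sigma_\psi=\epsilon^m$. Every matrix in $\Exact_{m,n}(\psi,\bta)$ has $L_\bta=\epsilon$, and no matrix with $L_\bta\ge\epsilon$ lies in $W_{m,n}(\psi/2,\bta)$. Theorem \ref{t:main} and Proposition \ref{p:up} give the two bounds.
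\end{proof}

\end{document}
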